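\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\R}{{\bf R}}
\newcommand{\Ee}{{\cal E}}
\newcommand{\Kk}{{\cal K}}
\newcommand{\Pp}{{\cal P}}
\newcommand{\Jj}{{\cal J}}
\newcommand{\Nn}{{\cal N}}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\newcommand{\eps}{\varepsilon}
\newcommand{\de}{\delta}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\title{Deformation and isotopy of symplectic forms for arbitrary $b^+$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a closed $4$-manifold with $b^+=1$, every deformation between cohomologous
symplectic forms is homotopic to an isotopy. We extend this theorem to all
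values of $b^+$: the cohomology class can always be confined to a round sphere
of dimension $b^+-1$. In general the sphere cannot be replaced by a point, but
it can for two large classes of deformations. As a consequence, volume is the
only obstruction to packing balls into a K\"ahler surface with $p_g>0$. When
$b^+=1$ we also treat families of any dimension.
\end{abstract}

\section{Introduction}

Let $X$ be a closed connected oriented $4$-manifold. A {\bf deformation} is a
smooth path of symplectic forms on $X$ inducing the given orientation, and an
{\bf isotopy} is a deformation with constant cohomology class. McDuff
\cite[Theorem~1.2]{M} proved that if $X$ is not of simple Seiberg--Witten type,
then every deformation with cohomologous ends is homotopic, with fixed ends, to
an isotopy. Li and Liu \cite{LL} extended this to all $X$ with $b^+=1$. As far
as we know this is still the best result; see \cite[\S3]{LN}. Both proofs
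inflate along holomorphic curves supplied by Seiberg--Witten theory. When
$b^+>1$ there are few such curves, and the method only reaches the deformations
described in \cite[Theorem~1.9]{M}.

We use positive currents in place of curves. Identify $H_2(X;\R)$ with
$H^2(X;\R)$ by Poincar\'e duality. For an almost complex structure $J$, let
$\Kk_J$ be the open convex cone of classes of symplectic forms that tame $J$.
Let $\Pp_J$ be the cone of classes of closed $J$-positive currents (see \S2).
A class $y\in\Pp_J$ is {\bf nef} if $y\cdot x\ge0$ for all $x\in\Pp_J$; in
particular $y^2\ge 0$. A {\bf curve} is a closed, reduced and irreducible
$J$-holomorphic curve, and it is {\bf negative} if its self-intersection is.
All our results rest on the following lemma, which is proved in \S2.

\begin{lemma}[Duality Lemma]\label{dual}
Suppose that $\Kk_J\neq\emptyset$.

\noindent{\rm (i)} The convex cone $\Pp_J$ is closed, and $a\in\Kk_J$ if and
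only if $a\cdot x>0$ for all nonzero $x\in\Pp_J$.

\noindent{\rm (ii)} Every $x\in\Pp_J$ is a convergent sum
$x=y+\sum_j c_j[C_j]$, where $y$ is nef, $c_j\ge0$, and the $C_j$ are negative
curves.
\end{lemma}

Part (i) is due to Sullivan \cite{Su}. Part (ii) is an almost complex form of
Siu's decomposition; compare \cite{TWZZ}. The estimates by which we prove it
come from OpenAI's proof of Donaldson's tamed-to-compatible conjecture
\cite{OAI}, whose revised edition also describes the compatible cone by
intersection positivity. We claim no originality for these estimates. What is
new here is the use made of the lemma.

Fix a deformation class $\Om$, that is, a path component of the space of
symplectic forms. Let $\Ee$ be the set of classes of symplectically embedded
spheres of square $-1$. We need two facts from \cite{M90,M92}.

\smallskip\noindent
(E1) The set $\Ee$ is the same for all forms in $\Om$. If a form in $\Om$ tames
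$J$, then each $E\in\Ee$ is a sum of classes of curves, so $E\in\Pp_J$.

\smallskip\noindent
(E2) Unless $X$ is a rational or ruled manifold or a blow-up of one,
$\Ee=\{E_1,\dots,E_n\}$ is finite and its elements are pairwise orthogonal.
This applies whenever $b^+>1$.

\smallskip
In the situation of (E2), choose a positive definite subspace
$V\subset H^2(X;\R)$ of dimension $b^+$ that is orthogonal to the $E_i$. Choose
also numbers $\la_i>0$ and $r>0$ with $r^2>\sum\la_i^2$, and put
$$
S=\Bigl\{\,v-\sum\la_iE_i\ :\ v\in V,\ v^2=r^2\Bigr\}.
$$
This is a sphere of dimension $b^+-1$, on which the volume and the areas of the
$E_i$ are constant. The class of any form in $\Om$ lies on such a sphere.

\begin{theorem}\label{main}
Let $X$ be any closed symplectic $4$-manifold other than a rational or ruled
manifold or a blow-up of one, and let $\Om$ and $S$ be as above. Then $\Om$
contains a form whose class lies in $S$. Moreover, any deformation in $\Om$
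whose ends have classes in $S$ is homotopic, with fixed ends, to a deformation
all of whose classes lie in $S$.
\end{theorem}

When $b^+=1$ the sphere consists of two points, and we recover the theorem of
McDuff and Li--Liu without Seiberg--Witten theory. The excluded manifolds have
$b^+=1$ and are covered by Theorem~\ref{iso} below.

\begin{remark}\label{KT}
The conclusion of McDuff's theorem, taken literally, is false for $b^+=2$. The
Kodaira--Thurston manifold has $b^+=2$ and carries a coframe with
$de^1=de^2=de^3=0$ and $de^4=e^1\wedge e^2$. The forms
$$
\cos\theta\,(e^1\wedge e^3+e^4\wedge e^2)+
\sin\theta\,(e^1\wedge e^4+e^2\wedge e^3)
$$
are symplectic. Their classes go once round a circle $S$, which is a
deformation retract of $\{a:a^2>0\}$. So this loop is not homotopic to an
isotopy, and any homotopic loop with classes in $S$ must cover all of $S$.
\end{remark}

\subsubsection*{Isotopies when $b^+>1$}

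The remaining $b^+-1$ parameters can be removed in two situations.

\begin{theorem}\label{iso}
Let $\om_t$, $0\le t\le1$, be a deformation with $[\om_0]=[\om_1]=a$. Assume
one of the following.

\noindent{\rm (L)} There are $b^+-1$ disjoint $\om_t$-Lagrangian tori, varying
smoothly with $t$, whose classes in $H_2(X;\R)$ are linearly independent.

\noindent{\rm (K)} The form $\om_t$ is K\"ahler for a smooth family of complex
structures $I_t$, and the $(1,1)$-part of $a$ has positive square for every
$I_t$.

\noindent Then $\om_t$ is homotopic, with fixed ends, to an isotopy.
\end{theorem}

Condition (L) is empty when $b^+=1$. Tori as in (L) exist, for instance, for
the standard forms on $S^1\times M$, where $M$ fibers over the circle. There
$b^+=b_1(M)$, and one takes products of $S^1$ with suitable simple closed
curves on distinct fibers.

We have not decided whether two cohomologous, deformation equivalent forms are
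always isotopic when $b^+>1$. Remark~\ref{KT} does not settle this, since its
two ends coincide. The nonisotopic forms on ruled surfaces in \cite{LWXZ} are
not deformation equivalent.

\subsubsection*{Embedding balls and blowing up}

Write $B(c)$ for the closed $4$-ball of capacity $c$, which has volume $c^2/2$.

\begin{cor}\label{pack}
Let $(X,\om)$ have $b^+>1$. Suppose that $\om$ is K\"ahler, or that $X$
contains $b^+-1$ disjoint Lagrangian tori with independent classes. Then
$B(c_1)\sqcup\dots\sqcup B(c_k)$ embeds symplectically in $X$ if and only if
$\sum c_i^2<[\om]^2$.
\end{cor}

For example, every product of two closed surfaces of positive genus, with any
areas, can be filled up to arbitrarily small volume by one ball. For tori and
K3 surfaces the corollary is due to Latschev--McDuff--Schlenk \cite{LMS} and
Entov--Verbitsky \cite{EV}. They perturb the complex structure to get rid of
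curves and then apply a Nakai--Moishezon criterion. We do the same, but
Lemma~\ref{dual} lets the perturbation be nonintegrable. The proof is in \S4.

\begin{cor}
Suppose that $(X,\om)$ contains $b^+-1$ disjoint Lagrangian tori with
independent classes. Then any two embeddings of
$B(c_1)\sqcup\dots\sqcup B(c_k)$ that miss these tori have isotopic blow-ups.
\end{cor}

\begin{proof}
The blow-ups are joined by a deformation that shrinks the balls, moves them and
enlarges them again \cite[\S3]{M}. This can be done in the complement of the
tori, which is connected. So (L) holds.
\end{proof}

\subsubsection*{The symplectic cone}

If $X$ is minimal and neither rational nor ruled, Theorem~\ref{main} shows that
the classes of forms in $\Om$ meet {\it every} maximal positive definite
subspace in a nonempty path-connected set. For K\"ahler surfaces we can say
more.

\begin{cor}\label{cone}
Let $(X,\om)$ be a K\"ahler surface. Suppose that the $(1,1)$-part of
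$a\in H^2(X;\R)$ has positive square, that $a\cdot[\om]>0$, and that
$a\cdot E>0$ for all $E\in\Ee$. Then $a$ is represented by a symplectic form
that is deformation equivalent to $\om$.
\end{cor}

Thus on a minimal K\"ahler surface the whole positive cone in $H^{1,1}$
consists of symplectic classes, whatever negative curves are present. Li and
Usher \cite{LU} obtained such classes for particular configurations of curves.

\subsubsection*{Families of forms when $b^+=1$}

Let $K$ be the canonical class of $\Om$, and put $k(A)=A^2-K\cdot A$. Let $\Nn$
be the set of classes of negative curves, taken over all $J$ that are tamed by
a form in $\Om$. Write $\Om_a$ for the space of forms in $\Om$ with class $a$,
and set
$$
m(a)=\inf\{-k(A): A\in\Nn,\ a\cdot A\le0\},\qquad \inf\emptyset=\infty.
$$

\begin{theorem}\label{fam}
Suppose that $b^+=1$ and $\Om_a\ne\emptyset$.

\noindent{\rm (i)} We have $m(a)\ge2$, and the pair $(\Om,\Om_a)$ is
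$(m(a)-1)$-connected.

\noindent{\rm (ii)} Let $\om,\om'\in\Om$ be positive on the same elements of
$\Nn$. Then the groups ${\rm Symp}(X,\om)\cap{\rm Diff}_0(X)$ and
${\rm Symp}(X,\om')\cap{\rm Diff}_0(X)$ are weakly homotopy equivalent.
\end{theorem}

The theorem of McDuff and Li--Liu is the $1$-connectivity in (i). Statements
like (ii) were known for $S^2\times S^2$ \cite{M00} and for rational surfaces
of Euler number at most $12$ \cite{ALLP}. The latter use the Nakai--Moishezon
theorem of Zhang \cite{Zh}; see \cite[\S2]{AKP} for a recent account.

\section{Positive currents}

Fix a $J$-Hermitian metric with fundamental form $F$, and use it to identify
$2$-vectors with $2$-forms. A {\it complex line} is a $2$-vector
$\xi=e\wedge Je$ with $|e|=1$. Equivalently, it is a simple $2$-vector with
self-dual part $\xi^+=F/2$. A {\it positive current} is a functional
$$
T(\alpha)=\int\alpha_x(\xi)\,d\la(x,\xi)
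$$
on $2$-forms, where $\la$ is a finite positive measure on the bundle of complex
lines. We write $\mu$ for the projection of $\la$ to $X$. The current is
{\it closed} if it vanishes on exact forms, and it then has a class $[T]$.

\begin{proof}[Proof of Lemma~\ref{dual}(i)]
A closed taming form is bounded below on complex lines. So $[T]$ bounds the
mass of $T$, and $[T]=0$ only if $T=0$. By weak compactness $\Pp_J$ is closed.
Elements of $\Kk_J$ are clearly positive on $\Pp_J\setminus0$.

If $a\notin\Kk_J$, the affine space of closed forms in class $a$ misses the
open convex cone of all taming $2$-forms. The Hahn--Banach theorem gives a
nonzero functional that is nonnegative on the cone and nonpositive on the
affine space. This is a closed positive current $T$ with $a\cdot[T]\le0$.
\end{proof}

For part (ii) we need three lemmas. In them $T$ and $T'$ are closed positive
currents, and $C$ denotes constants that do not depend on the point $x$ or on
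the small number $\eps$. Fix a smooth nonincreasing function $\phi$ that equals
$1$ on $[0,\frac12]$ and $0$ on $[1,\infty)$. If $r$ is the distance from a
point, $\nabla^\perp r$ denotes the component of $\nabla r$ normal to $\xi$.

\begin{lemma}\label{mono}
We have $\mu(B_\eps(x))\le C\eps^2$, and the density
$$
\nu(x)=\lim_{\eps\to0}\mu(B_\eps(x))/\pi\eps^2
$$
exists at every $x$. The functions
$$
h_\eps(x)=\int_{B_\eps(x)}r^{-2}|\nabla^\perp r|^2\,d\la,\qquad r=d(x,\cdot),
$$
are uniformly bounded and tend pointwise to $0$.
\end{lemma}

\begin{proof}
The $1$-form $\beta=-r\,dr\circ J$ satisfies $d\beta(\xi)=2+O(r)$ and
$(dr\wedge\beta)(\xi)=r(1-|\nabla^\perp r|^2)$. Put
$$
I(\eps)=\int\phi(r/\eps)\,d\mu,\qquad
Q(\eps)=\int(r/\eps)\,|\phi'(r/\eps)|\,|\nabla^\perp r|^2\,d\la .
$$
The equation $T(d(\phi(r/\eps)\beta))=0$ reads $\eps I'-2I=Q+O(\eps)I$. Hence
$$
\bigl(e^{C\eps}\eps^{-2}I\bigr)'\ge\eps^{-3}Q\ge0,
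$$
with $C$ independent of $\phi$. Letting $\phi$ tend to the indicator function
of $[0,1)$ gives the first two claims. For our fixed $\phi$, integration gives
$\int_0^{\eps_0}\eps^{-3}Q\,d\eps\le C$. By Fubini's theorem this bounds
$h_{\eps_0/2}$. Since $\mu$ has no atoms, $h_\eps(x)\to0$.
\end{proof}

For nearby points $x,y$ let $\tau$ be parallel transport from $y$ to $x$ along
the short geodesic. We use the variables $(x,\xi)$ and $(y,\xi')$ in double
integrals, and write $d=d(x,y)$.

\begin{lemma}\label{heat}
{\rm (i)} If the density $\nu'$ of $T'$ vanishes $\mu$-almost everywhere, then
$[T]\cdot[T']\ge0$.

\noindent{\rm (ii)}
$\iint_{d<\eps}|\xi-\tau\xi'|^2\,d\la\,d\la\le C\eps^4$.
\end{lemma}

\begin{proof}
Let $H_\eps(x,y)$ be the kernel of $e^{-\eps^2\Delta}$ on $2$-forms. The smooth
closed form $*e^{-\eps^2\Delta}T'$ represents $[T']$, so
$$
[T]\cdot[T']=\iint\langle\xi,*H_\eps(x,y)\xi'\rangle\,d\la\,d\la'.
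$$
The short-time expansion of the heat kernel \cite[Theorem~2.30]{BGV} gives
$$
H_\eps=p\,\eps^{-4}e^{-d^2/4\eps^2}\,\tau
+O\bigl(\eps^{-2}e^{-d^2/4\eps^2}+\eps^2\bigr).
$$
Here $p(x,y)\ge0$ is smooth, supported near the diagonal, and positive on it.
The self-dual and anti-self-dual parts of a unit simple $2$-vector both have
squared norm $\frac12$. Therefore
$$
\langle\xi,*\tau\xi'\rangle
=\tfrac12|\xi-\tau\xi'|^2-\tfrac14|F_x-\tau F_y|^2
\ge\tfrac12|\xi-\tau\xi'|^2-Cd^2 .
$$
It follows that, for some $c>0$,
$$
[T]\cdot[T']\ge c\,\eps^{-4}\iint_{d<\eps}|\xi-\tau\xi'|^2\,d\la\,d\la'
-C\int G_\eps\,d\mu-C\eps^2,
$$
where $G_\eps(x)=\eps^{-2}\int e^{-d^2/8\eps^2}\,d\mu'(y)$. By
Lemma~\ref{mono}, $G_\eps$ is uniformly bounded and tends to $0$ wherever
$\nu'=0$. Dominated convergence gives (i), and taking $T'=T$ gives (ii).
\end{proof}

\begin{lemma}\label{closed}
The current $f(\nu)T$ is closed whenever $f$ is a pointwise limit of uniformly
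bounded smooth functions.
\end{lemma}

\begin{proof}
By dominated convergence we may assume that $f$ is smooth. For a suitable
constant $\kappa>0$, the smooth functions
$$
\nu_\eps(x)=\kappa\eps^{-2}\int\phi(d/\eps)\,d\mu(y)
$$
are uniformly bounded and converge pointwise to $\nu$. We have
$T(d(f(\nu_\eps)\alpha))=0$ for every $1$-form $\alpha$. So it suffices to show
that
\begin{equation}\label{grad}
\int\bigl|\,d\nu_\eps|_\xi\,\bigr|\,d\la\longrightarrow0,
\end{equation}
where $d\nu_\eps|_\xi$ is the restriction to the plane of $\xi$.

Fix $(x,\xi)$ and a unit vector $e$ with $\xi=e\wedge Je$. Use normal
coordinates $z=\exp_x^{-1}y$ and put $\psi(z)=\phi(|z|/\eps)$. Then
$$
d\nu_\eps(e)=-\kappa\eps^{-2}\int\langle\nabla\psi,e\rangle\,d\mu
=-\kappa\eps^{-2}\int\langle\nabla\psi\wedge Je,\xi\rangle\,d\mu .
$$
The differential of $\exp_x^{-1}$ is $\tau+O(d^2)$. Applying $T$ to
$d(\psi\,\langle Je,dz\rangle)$ therefore gives
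$$
\int\langle\nabla\psi\wedge Je,\tau\xi'\rangle\,d\la(y,\xi')=O(\eps^3).
$$
So, with an error $O(\eps)$, we may replace $\xi$ by $\zeta=\xi-\tau\xi'$ in
the formula for $d\nu_\eps(e)$.

Now $\nabla\psi=uz$ for a scalar $u$ with $|u|\le C\eps^{-2}$. If $z^\perp$ is
the component of $z$ normal to $\xi$, then
$z\wedge Je=\langle z,e\rangle\xi+z^\perp\wedge Je$. Also
$\langle\xi,\zeta\rangle=\frac12|\zeta|^2$. Thus the integral in (\ref{grad})
is at most
$$
C\eps^{-4}\iint_{d<\eps}\bigl(\eps|\zeta|^2+|z^\perp||\zeta|\bigr)\,d\la\,d\la
+C\eps .
$$
With $r=d(y,\cdot)$ we have $|z^\perp|=r|\nabla^\perp r|$ at $(x,\xi)$.
Integrating first over $(x,\xi)$ and using Lemma~\ref{mono}, we find
$$
\iint_{d<\eps}|z^\perp|^2\,d\la\,d\la\le\eps^4\int h_\eps\,d\mu=o(\eps^4).
$$
Lemma~\ref{heat}(ii) and the Cauchy--Schwarz inequality now give (\ref{grad}).
\end{proof}

\subsection*{Proof of Lemma~\ref{dual}(ii)}

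We quote two theorems.

\smallskip\noindent
(a) A closed $2$-current of finite mass, whose mass measure has positive upper
$2$-density almost everywhere, is rectifiable with real multiplicity
\cite[Theorem~32.1]{Si}.

\smallskip\noindent
(b) A closed integer-rectifiable $2$-current of finite mass in $(X,J)$, whose
oriented tangent planes are complex lines, is a finite sum of curves with
positive integer coefficients \cite{RT}. The hypothesis in \cite{RT} that $J$
be locally compatible with a symplectic form always holds in dimension $4$
\cite{Le}.

\smallskip
Let $Z_1=\{\nu\ge1\}$ and $Z_k=\{\frac1k\le\nu<\frac1{k-1}\}$ for $k\ge2$. By
Lemma~\ref{closed}, $T_k=\nu^{-1}1_{Z_k}T$ is closed. By the differentiation
theorem for Radon measures, $\mu_k=\nu^{-1}1_{Z_k}\mu$ has density $1$ at
$\mu_k$-almost every point. We can write $T_k=\bar\xi\,\mu_k$, where
$\bar\xi(x)$ is an average of complex lines. Then $\bar\xi^+=F/2$, so the mass
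measure of $T_k$ is comparable to $\mu_k$. By (a), $T_k$ is rectifiable. Hence
$\bar\xi$ is simple almost everywhere, and so is a complex line. The mass
measure is therefore $\mu_k$ itself, and the multiplicity is $1$. By (b), $T_k$
is a finite sum of curves.

The current $\nu T_k=1_{Z_k}T$ is also closed. By the constancy theorem, $\nu$
is constant almost everywhere on each of these curves. We conclude that
$$
T=R+\sum_jc_jC_j,\qquad R=1_{\{\nu=0\}}T,
$$
where $R$ is closed and positive, the $C_j$ are curves, $c_j>0$, and the sum
converges in mass.

Let $T'$ be any closed positive current. By the density comparison theorems
\cite[Theorem~3.2]{Si}, the set $\{\nu'>0\}$ has $\si$-finite $2$-dimensional
Hausdorff measure, and any such set meets $\{\nu=0\}$ in a $\mu$-null set.
Lemma~\ref{heat}(i) then gives $[R]\cdot[T']\ge0$, so $[R]$ is nef.

A curve $C$ with $C^2\ge0$ is nef as well. To see this, decompose $T'$ as
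above, and use $[R']\cdot[C]\ge0$ and positivity of intersections. We may
therefore take $y=[R]+\sum_{C_j^2\ge0}c_j[C_j]$. \qed

\section{Deformations on arbitrary $X$}

Call $J$ {\bf regular} if all its negative curves are embedded spheres of
square $-1$. The next two lemmas are standard.

\begin{lemma}\label{gen}
Let $J_z$, $z\in D^d$, be a smooth family of almost complex structures. After
an arbitrarily small perturbation, every $J_z$-curve $C$ has $k(C)\ge-d$. A
negative curve with $k(C)\ge-1$ is an embedded sphere of square $-1$. In
particular, if $d\le1$ the perturbed $J_z$ are all regular. If finitely many
disjoint spheres of square $-1$ are holomorphic for all $J_z$, the perturbation
can be chosen to keep them so.
\end{lemma}

\begin{proof}
If $C$ has geometric genus $g$, the adjunction formula says that
$C^2+K\cdot C=2g-2+2\de$, where $\de\ge0$ vanishes exactly when $C$ is
embedded. The index of $C$ is $2g-2-2K\cdot C=k(C)-2\de$. In a generic family
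it is at least $-d$ \cite[Ch.~3]{MS}. It suffices to perturb away from the
given spheres, because every other curve has injective points there.

The number $k(C)$ is even. So $k(C)\ge-1$ and $C^2<0$ imply
$K\cdot C\le C^2\le-1$. Adjunction then forces $g=\de=0$ and $C^2=-1$.
\end{proof}

\begin{lemma}\label{sel}
Let $\om_z$ be symplectic forms taming $J_z$, for $z\in D^d$. Let
$b_z\in\Kk_{J_z}$ depend smoothly on $z$, with $b_z=[\om_z]$ on
$\partial D^d$. Then $\om_z$ is homotopic through symplectic forms, relative to
$\partial D^d$, to a family $\si_z$ with $[\si_z]=b_z$.
\end{lemma}

\begin{proof}
Let $s$ be a linear map that assigns a closed representative to each class.
Near an interior point $z_0$ use the forms $\si+s(b_z-b_{z_0})$, where $\si$ is
a closed form in class $b_{z_0}$ that tames $J_{z_0}$. Near the boundary use
$\om_z+s(b_z-[\om_z])$. These forms tame $J_z$, and a partition of unity on
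$D^d$ combines them into $\si_z$. The segment from $\om_z$ to $\si_z$ consists
of forms taming $J_z$.
\end{proof}

\subsection*{Proof of Theorem~\ref{main}}

Put $e=\sum\la_iE_i$ and $B=\{v\in V:|v|\le r\}$, where $|v|^2=v^2$. In the
first two steps $J$ is regular and is tamed by a form in $\Om$. Thus every
$x\in\Pp_J$ has the form $y+\sum c_iE_i$, with $y$ nef and $c_i\ge0$.

\medskip\noindent
{\bf Step 1: $\Kk_J$ meets $B-e$.}
If not, there is a class $x\ne0$ that is nonnegative on $\Kk_J$ and nonpositive
on $B-e$. By Lemma~\ref{dual}(i) and the bipolar theorem, $x\in\Pp_J$. Write
$$
x=y+\sum c_iE_i,\qquad y=y^++y^--\sum m_iE_i ,
$$
where $y^+\in V$, and $y^-$ is orthogonal to $V$ and to the $E_i$. The
intersection form is negative definite on $V^\perp$, so $y^2\ge0$ gives
$\sum m_i^2\le|y^+|^2$. The condition on $B-e$ says that
$$
r|y^+|\le x\cdot e=\sum\la_im_i-\sum\la_ic_i
\le\Bigl(\sum\la_i^2\Bigr)^{1/2}|y^+|-\sum\la_ic_i .
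$$
Since $r^2>\sum\la_i^2$, we get $y^+=0$ and $c_i=0$ for all $i$. Then $y^2\ge0$
forces $y=0$. So $x=0$, a contradiction.

\medskip\noindent
{\bf Step 2: Moving out to the sphere.}
Suppose that $v\in B$ and $v-e\in\Kk_J$. Then $(v-e)^2>0$, so $v\ne0$. Put
$s=r/|v|\ge1$. The class
$$
sv-e=s(v-e)+(s-1)e
$$
lies in $S$ and takes the value $\la_i>0$ on $E_i$. It is also positive on each
nonzero nef class $y$, since $e\cdot y\ge0$ by (E1). By Lemma~\ref{dual} it
lies in $\Kk_J$. All symplectic forms taming $J$ belong to $\Om$, by convexity.
This proves the first assertion.

\medskip\noindent
{\bf Step 3: Paths.}
Given the deformation $\om_t$, choose a smooth path of regular $\om_t$-tame
structures $J_t$ by Lemma~\ref{gen}. The set
$$
\{(t,v)\in[0,1]\times B: v-e\in\Kk_{J_t}\}
$$
is relatively open. Its slices are convex, and are nonempty by Step 1. A
partition of unity gives a smooth section $v_t$ with $v_t-e=[\om_t]$ for
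$t=0,1$. By Step 2,
$$
b_t=rv_t/|v_t|-e\ \in\ S\cap\Kk_{J_t},
$$
and $b_t=[\om_t]$ at the ends. Now apply Lemma~\ref{sel}. \qed

\section{Isotopies and packings}

When $b^+=1$, the light cone lemma controls all nef classes. In general we
obtain the same control if all positive currents are nearly orthogonal to a
positive definite subspace $W\subset H^2(X;\R)$ of dimension $b^+-1$. Given
such a $W$, write $x=x'+x''$ with $x'\in W$ and $x''\in W^\perp$. Note that the
intersection form on $W^\perp$ has exactly one positive direction.

\begin{lemma}\label{cont}
For each $C\ge1$ there is $\de>0$ with the following property. Let
$w\in\Kk_J$ and $a\in H^2(X;\R)$, and suppose that

\noindent{\rm (i)} $|x'|\le\de\,(w\cdot x)$ for all $x\in\Pp_J$;

\noindent{\rm (ii)} $|a'|,|w'|\le C$, and the numbers $(a'')^2$, $(w'')^2$,
$a''\cdot w''$ lie in $[1/C,C]$.

\noindent Then $a\in\Kk_J$ if and only if $a$ is positive on every negative
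curve.
\end{lemma}

\begin{proof}
By Lemma~\ref{dual} it suffices to show that $a\cdot y>0$ when $y$ is nef and
$w\cdot y=1$. Put $u=w''/|w''|$ and write $y''=\alpha u+y_0$ and
$a''=\beta u+a_0$, with $y_0,a_0$ orthogonal to $u$. The intersection form is
negative definite on $(W+\R u)^\perp$; let $\|\cdot\|$ be the corresponding
norm.

Assume $C\de\le\frac12$. Then $y''\cdot w''\ge1-C\de$ gives
$\alpha\ge\frac12C^{-1/2}$. From $y^2\ge0$ and $|y'|\le\de$ we get
$\|y_0\|\le\alpha+\de$. Moreover $\|a_0\|<\beta\le C^{3/2}$, so
$$
\beta-\|a_0\|=(a'')^2/(\beta+\|a_0\|)\ge\tfrac12C^{-5/2}.
$$
Hence
$$
a\cdot y\ge\alpha\beta-\|a_0\|(\alpha+\de)-C\de
\ge\tfrac14C^{-3}-(C^{3/2}+C)\de ,
$$
which is positive for small $\de$.
\end{proof}

\begin{prop}\label{core}
Let $\om_t$ be a deformation, whose ends need not be cohomologous. Let $a$ be a
class with $a\cdot[\om_0]>0$ and $a\cdot E>0$ for all $E\in\Ee$. Suppose either
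that {\rm (K)} holds for $\om_t$ and $a$, or that {\rm (L)} holds, $a^2>0$ and
$a$ vanishes on the tori. Then there is a smooth path of $\om_t$-tame
structures $J_t$ with $a\in\Kk_{J_t}$ for all $t$.
\end{prop}

\begin{proof}
Put $w_t=[\om_t]$. In each case we construct an open set of paths $J_t$ for
which the hypotheses of Lemma~\ref{cont} hold. By Lemma~\ref{gen} this set
contains a path of regular structures. Since $a$ is positive on $\Ee$, the
result then follows.

\medskip\noindent
{\bf Case (K).}
Let $W_t$ be the space of real parts of $I_t$-holomorphic $2$-forms. It
consists of the self-dual harmonic forms orthogonal to $\om_t$. So it has
dimension $b^+-1$, is positive definite, and varies continuously with $t$. Here
$w_t''=w_t$, and $a''$ is the $(1,1)$-part of $a$. By the light cone lemma
$a''\cdot w_t\neq0$ for all $t$, and so this number stays positive. By
compactness, condition (ii) holds with a single $C$.

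The forms in $W_t$ vanish on $I_t$-complex lines. Hence if $J_t$ is close
enough to $I_t$, we have $|\eta(\xi)|\le\de\,\om_t(\xi)$ for all $J_t$-complex
lines $\xi$ and all $\eta\in W_t$ with $[\eta]^2=1$. Integrating against a
positive current gives (i).

\medskip\noindent
{\bf Case (L).}
Let $L_1,\dots,L_m$ be the tori, where $m=b^+-1$. They span an isotropic
subspace $N$ that is orthogonal to $a$ and to every $w_t$. The form on
$N^\perp/N$ has one positive direction. So, as before, $a\cdot w_t>0$ for all
$t$.

By Weinstein's neighborhood theorem with parameters, we may pull back by an
ambient isotopy and assume the following. The tori do not depend on $t$, and
they have disjoint neighborhoods $U_i=T^2\times D$ on which
$$
\om_t=dp_1\wedge dq_1+dp_2\wedge dq_2,\qquad
q\in\R^2/{\bf Z}^2,\quad p\in D\subset\R^2 .
$$
Since the classes $[L_i]$ are independent, after shrinking $D$ there are closed
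forms $\theta_i$ on $X$ that equal $dq_1\wedge dq_2$ on $U_i$ and vanish on
$U_j$ for $j\ne i$. Fix a function $f(p)\ge0$ with compact support in $D$ and
integral $1$. Let $\rho_i=-f\,dp_1\wedge dp_2$ on $U_i$, extended by zero. Then
$[\rho_i]=\pm[L_i]$ and $[\rho_i]\cdot[\theta_j]=\de_{ij}$.

For large $M$ put $\eta_i=\theta_i+M\rho_i$, and let $W$ be the span of the
$[\eta_i]$. We have
\begin{equation}\label{gram}
[\eta_i]\cdot[\eta_j]=[\theta_i]\cdot[\theta_j]+2M\de_{ij},
\end{equation}
so $W$ is positive definite of dimension $m$. The numbers $a\cdot[\eta_i]$ and
$w_t\cdot[\eta_i]$ do not depend on $M$. Hence $|a'|$ and $|w_t'|$ are
$O(M^{-1/2})$, and (ii) holds with a constant $C$ independent of $t$ and of
large $M$.

Put $h=\sqrt{1+Mf}$. Choose $\om_t$-compatible structures $J_t^M$ that do not
depend on $M$ outside the $U_i$, and that are given on each $U_i$ by
$$
J\partial_{p_k}=h\,\partial_{q_k},\qquad
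J\partial_{q_k}=-h^{-1}\partial_{p_k},\qquad k=1,2 .
$$
The metric on $U_i$ is then $h|dp|^2+h^{-1}|dq|^2$, and the forms
$\gamma_k=h\,dp_k+\sqrt{-1}\,dq_k$ have type $(1,0)$. On $U_i$ we have
$$
\eta_i=-{\rm Re}(\gamma_1\wedge\gamma_2)+dp_1\wedge dp_2 .
$$
The first term vanishes on complex lines, and the second has norm
$h^{-1}\le1$. On $U_j$ with $j\ne i$ the form $\eta_i$ vanishes, and outside
the $U_j$ nothing depends on $M$. So there is a constant $C_1$, independent of
$M$ and $t$, such that
$$
|\eta_i(\xi)|<C_1\,\om_t(\xi)
$$
for all $J_t^M$-complex lines $\xi$. For fixed $M$ this persists for all $J_t$
close to $J_t^M$. It gives $|x\cdot[\eta_i]|\le C_1\,w_t\cdot x$ for
$x\in\Pp_{J_t}$. By (\ref{gram}), for large $M$,
$$
|x'|\le C_1\sqrt{m/M}\;w_t\cdot x .
$$
Thus (i) holds once $M$ is large enough.
\end{proof}

\subsection*{Proof of Theorem~\ref{iso} and Corollary~\ref{cone}}

In Theorem~\ref{iso} the class $a=[\om_0]$ satisfies the hypotheses of
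Proposition~\ref{core}. Apply Lemma~\ref{sel} with $b_t=a$. For
Corollary~\ref{cone}, apply the proposition to the constant deformation. The
resulting form in class $a$ tames the same $J$ as $\om$ does, and so is joined
to $\om$ by a segment of symplectic forms. \qed

\subsection*{Proof of Corollary~\ref{pack}}

The volume condition is necessary. For the converse, blow up $k$ small balls of
capacities $\eps_i<c_i$. This gives a form $\widetilde\om$ on $\widetilde X$ in
the class $[\om]-\sum\eps_iE_i$, with exceptional spheres $\Sigma_i$ in the
classes $E_i$. In the Lagrangian case we place the balls away from the tori. In
the K\"ahler case we first isotope $\om$ through K\"ahler forms so that it is
flat near the $k$ points. Then $\widetilde\om$ can be taken to be K\"ahler on
the complex blow-up \cite[\S5]{MP}.

Put $a=[\om]-\sum c_iE_i$. Then $a^2>0$, $a\cdot[\widetilde\om]>0$ and
$a\cdot E_i>0$. By (E2), any other exceptional class $E$ of $\widetilde X$ is
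orthogonal to the $E_i$, so $a\cdot E=[\widetilde\om]\cdot E>0$. Further, $a$
has type $(1,1)$ in the K\"ahler case and vanishes on the tori in the
Lagrangian case.

Proposition~\ref{core}, applied to the constant deformation, now gives an
$\widetilde\om$-tame $J$ with $a\in\Kk_J$. In its proof we may start from a
structure for which the $\Sigma_i$ are holomorphic, and by Lemma~\ref{gen} they
can be kept so. Let $\si$ be a symplectic form in class $a$ that tames $J$. The
forms $(1-s)\widetilde\om+s\si$, $0\le s\le1$, are symplectic and are positive
on the $\Sigma_i$. Their classes differ from $[\om]$ only by multiples of the
$E_i$.

Blow this family down as in \cite[\S2.1]{MP}; see also \cite[\S2]{LMS}. We
obtain an isotopy of forms on $X$ that starts at $\om$ and ends at a form
admitting disjoint balls of capacities $c_1,\dots,c_k$. Moser's theorem carries
these balls into $(X,\om)$. \qed

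\section{Families when $b^+=1$}

Suppose that $b^+=1$ and $\Om_a\ne\emptyset$. By the light cone lemma,
$a\cdot[\om]>0$ for all $\om\in\Om$. Lemma~\ref{cont} with $W=0$ then gives the
following criterion, for every $J$ tamed by a form in $\Om$:
\begin{equation}\label{NM}
a\in\Kk_J\iff a\cdot C>0\ \mbox{ for every negative curve }C .
\end{equation}

\subsection*{Proof of Theorem~\ref{fam}}

(i) By Lemma~\ref{gen}, a class $A\in\Nn$ with $k(A)\ge-1$ belongs to $\Ee$,
and so has $a\cdot A>0$. Hence $m(a)\ge2$.

Let $\om_z$, $z\in D^d$, be a family in $\Om$ with boundary in $\Om_a$, where
$d<m(a)$. We may assume that it is smooth. Choose $\om_z$-tame structures $J_z$
as in Lemma~\ref{gen}. Every negative $J_z$-curve has $-k(C)\le d<m(a)$, and
therefore $a\cdot C>0$. By (\ref{NM}), $a\in\Kk_{J_z}$ for all $z$.
Lemma~\ref{sel} now homotopes the family into $\Om_a$, relative to the
boundary.

\smallskip
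(ii) Put $a=[\om]$ and $a'=[\om']$. Let $\Jj_a$ be the space of almost complex
structures tamed by some form in $\Om_a$. By (\ref{NM}), $\Jj_a=\Jj_{a'}$.

The rest of the argument is that of \cite{M00}. The space of pairs $(\si,J)$,
with $\si\in\Om_a$ taming $J$, projects to both $\Om_a$ and $\Jj_a$. These
projections are ${\rm Diff}_0(X)$-equivariant weak equivalences, because taming
is an open condition and their fibers are respectively contractible and convex.
By (i) the space $\Om_a$ is connected, so by Moser's theorem it is a single
orbit of ${\rm Diff}_0(X)$. Its homotopy quotient is therefore a classifying
space for ${\rm Symp}(X,\om)\cap{\rm Diff}_0(X)$. The same holds for $a'$. Both
classifying spaces are thus weakly equivalent to the homotopy quotient of
$\Jj_a=\Jj_{a'}$. \qed

\end{document}
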